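\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,a4wide,hyperref}
\newcommand{\leb}{\operatorname{Leb}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Exponential mixing on every closed orientable three-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Smooth realization, Gibbs-Markov-Young structure, hyperbolic times, decay of correlations, passive scalar}

\begin{abstract}
We show that every closed orientable three-manifold carries a $C^\infty$ volume preserving diffeomorphism with nonzero Lyapunov exponents and exponential decay of correlations. It is obtained by surgery from a partially hyperbolic diffeomorphism whose center direction is expanded only on average. The rate comes from the Gibbs-Markov-Young structures with exponential tail of Alves and Li. The same surgery gives a real-analytic volume preserving flow with exponential decay of correlations. As an application, we obtain a steady analytic incompressible velocity field on the flat three-torus which mixes passive scalars exponentially fast.
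\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1979 Katok \cite{K} showed that every closed surface carries an area preserving $C^\infty$ diffeomorphism which is Bernoulli and has nonzero Lyapunov exponents. Brin, Feldman and Katok \cite{BFK} then found Bernoulli diffeomorphisms on all closed manifolds of higher dimension. Dolgopyat and Pesin \cite{DP} obtained such examples with no zero exponent, and Hu, Pesin and Talitskaya \cite{HPT} treated flows. Thus topology does not restrict the qualitative forms of chaos.

Rates of mixing are a different matter. These constructions slow the dynamics down until it is tangent to the identity along an invariant set, which rules out exponential decay of correlations. The best general result we know, due to Pesin, Senti and Shahidi \cite{PSS}, gives polynomial decay on every surface. This leaves the realization problem for exponential mixing: which manifolds carry a smooth volume preserving system with this property? The main known sources are Anosov diffeomorphisms, Anosov flows \cite{D,TZ} and certain partially hyperbolic diffeomorphisms \cite{Ya}. See also \cite{BCS,COSY} for criteria based on strong positive recurrence. In dimension three, partial hyperbolicity is very restrictive: the sphere has no partially hyperbolic diffeomorphism, and the torus has none isotopic to the identity \cite{BI}. We know of no earlier exponentially mixing smooth volume preserving system on $S^3$, or in the identity class of $\TT^3$.

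The second of these cases is a familiar problem in the theory of fluid mixing. Time-periodic exponential mixers on tori were constructed with limited regularity in \cite{EZ,ELM}, and smooth ones with random time dependence in \cite{BCG}. To our knowledge, the existence of a smooth time-periodic or steady example has remained open.

A general route to exponential mixing is provided by the towers of Young \cite{Y}. For systems with a non-uniformly expanding center-unstable direction, towers can be built from the hyperbolic times of \cite{ABV}, but the first constructions lost too much to give exponential tails. Building on work of Gou\"ezel \cite{G}, Alves and Li \cite{AL} removed this loss by accounting, at each step, for every point that has a hyperbolic time. As a result, an exponential tail of hyperbolic times becomes an exponential tail of recurrence times. Their towers are also local, and this is what will let us move them from one manifold to another.

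The purpose of this paper is to solve the realization problem for all closed orientable three-manifolds. We start from the suspension of a hyperbolic automorphism of $\TT^2$ and remove one closed orbit. Every closed orientable three-manifold is a filling of a finite cover of what remains, by a theorem of Hilden, Lozano and Montesinos \cite{HLM}. We observe that the suspension flow and its volume extend analytically to all these fillings, with no slowing down. Next we perturb a long time map of the flow, away from the removed orbit, so that hyperbolic times have an exponential tail. The construction of \cite{AL} gives a tower, and we lift it to the cover.

Several ingredients have predecessors. Our surgery is the blow-up and collapse of Fried \cite{F}, carried out along the slope of the boundary orbits, which his operation excludes. Volume preserving blow-ups appear in \cite{KL}. The suspension flow in the figure-eight knot complement was studied in \cite{BW}, and a knot made of heteroclinic orbits occurs in \cite{BP}. The perturbation is of the type used in \cite{SW,BB}, and Yang \cite{Ya} has applied \cite{AL} to conservative diffeomorphisms with one-dimensional center. Our time change for flows comes from the contact forms of Thurston and Winkelnkemper \cite{TW}.

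\subsection{Gibbs-Markov-Young structures}
We recall the notion of \cite{Y,AL}. Let $f$ be a $C^2$ diffeomorphism of a Riemannian manifold, not necessarily compact. Consider continuous families $\Gamma^u$ and $\Gamma^s$ of embedded $C^1$ disks of complementary dimensions. Suppose that each $\gamma^u\in\Gamma^u$ crosses each $\gamma^s\in\Gamma^s$ at a single point, with angle bounded below, and let $\Lambda$ be the set of crossing points. An \emph{$s$-subset} is the part of $\Lambda$ lying on a subfamily of $\Gamma^s$, and a \emph{$u$-subset} is the part lying on a subfamily of $\Gamma^u$. Below, distances are measured inside the iterates of these disks, and $J^u$ is the Jacobian along the iterates of the disks of $\Gamma^u$.

\begin{definition}
The set $\Lambda$ is a \emph{Gibbs-Markov-Young (GMY) structure} if the following hold for some $C>0$, $0<\beta<1$ and $0<\alpha\le1$.
\begin{itemize}
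\item[(P$_0$)] $\leb_\gamma(\Lambda\cap\gamma)>0$ for all $\gamma\in\Gamma^u$.
\item[(P$_1$)] There are disjoint $s$-subsets $\Lambda_i$ covering each $\Lambda\cap\gamma^u$ mod $0$, and integers $R_i\geq1$, such that $f^{R_i}(\Lambda_i)$ is a $u$-subset. For $x\in\Lambda_i$ we have $f^{R_i}(\gamma^s(x))\subset\gamma^s(f^{R_i}x)$ and $f^{R_i}(\gamma^u(x))\supset\gamma^u(f^{R_i}x)$.
\item[(P$_2$)] $\dist(f^nx,f^ny)\le C\beta^n$ for $y\in\gamma^s(x)$ and $n\ge0$.
\item[(P$_3$)] For $x,y\in\Lambda_i$ on the same $\gamma^u$ and $0\le n<R_i$,
\[
\dist(f^nx,f^ny)\le C\beta^{R_i-n}\dist(f^{R_i}x,f^{R_i}y),\quad
\log\frac{J^uf^{R_i}(x)}{J^uf^{R_i}(y)}\le C\dist(f^{R_i}x,f^{R_i}y)^\alpha .
\]
\item[(P$_4$)] $\log\prod_{j\ge n}J^uf(f^jx)/J^uf(f^jy)\le C\beta^n$ for $y\in\gamma^s(x)$. The holonomies along $\Gamma^s$ are absolutely continuous, with Jacobian given by this product for $n=0$.
\end{itemize}
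The \emph{recurrence time} $R$ equals $R_i$ on $\Lambda_i$, and the maps $f^{R_i}|\Lambda_i$ are the \emph{branches}. The structure has \emph{exponential tail} if $\leb_\gamma\{R>n\}=O(e^{-cn})$ on the disks of $\Gamma^u$, for some $c>0$.

We call the structure \emph{solid} if each $\gamma^u$ is contained in $\Lambda$, each $\gamma^u\cap\Lambda_i$ is a disk which $f^{R_i}$ maps onto an element of $\Gamma^u$, and (P$_3$) holds with fixed constants for all compositions of branches.
\end{definition}

\subsection{Exponentially mixing diffeomorphisms and flows}
From now on $M$ is a closed connected orientable three-manifold, and $m$ is a probability measure on $M$ with smooth positive density. We write
\[
\mathcal C_m(\varphi,\psi)=\Big|\int\varphi\psi\,dm-\int\varphi\,dm\int\psi\,dm\Big|.
\]

\begin{definition}
An $m$-preserving diffeomorphism or flow $f^t$ is \emph{exponentially mixing} if for each $0<\eta\le1$ there are $C,d>0$ such that
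\[
\mathcal C_m(\varphi,\psi\circ f^t)\le Ce^{-dt}\|\varphi\|_{C^\eta}\|\psi\|_{C^\eta}
\]
for all $t\ge0$ and all $\eta$-H\"older functions $\varphi,\psi$ on $M$.
\end{definition}

It is enough to prove such a bound for $C^1$ functions. Indeed, an $\eta$-H\"older function of norm one is uniformly $O(\varepsilon^\eta)$-close to a function of $C^1$ norm $O(\varepsilon^{-1})$, and we may take $\varepsilon$ exponentially small in $t$.

\begin{maintheorem}\label{t.A}
For every $M$ and $m$ there is a $C^\infty$ diffeomorphism $f$ of $M$ preserving $m$ such that:
\begin{enumerate}
\item $f$ is the time-one map of a $C^\infty$ time-periodic vector field preserving $m$;
\item $f$ has no zero Lyapunov exponent, $m$-almost everywhere;
\item for some invariant link $L$ and some Riemannian metric on $M\setminus L$, the map $f$ has a GMY structure with exponential tail and $\gcd\{R_i\}=1$, whose SRB measure is $m$;
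\item $f$ is exponentially mixing.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}\label{t.B}
For every $M$ and $m$ there is a $C^\infty$ vector field on $M$ whose flow preserves $m$ and is exponentially mixing. If $M$ and $m$ are real-analytic, the vector field can be taken real-analytic.
\end{maintheorem}

Theorem~\ref{t.A} is proved in Section~\ref{s.gmy} and Theorem~\ref{t.B} in Section~\ref{s.flow}. The first does not follow from the second, since the time-one map of a flow has a zero exponent. Our method leaves open the sphere $S^2$, the identity class of $\TT^2$, non-orientable three-manifolds and general manifolds of higher dimension.

\subsection{Statistical properties}
The structure in Theorem~\ref{t.A} also controls fluctuations of time averages.

\beg\-\ignorespaces\unskip
\begin{maincorollary}[Large deviations]\label{c.C}
Let $f$ be the diffeomorphism of Theorem~\ref{t.A}. For each continuous $\varphi\colon M\to\RR$ and each $\varepsilon>0$ there is $c>0$ such that
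\[
m\Big\{\Big|\frac1n\sum_{j=0}^{n-1}\varphi\circ f^j-\int\varphi\,dm\Big|>\varepsilon\Big\}=O(e^{-cn}).
\]
\end{maincorollary}

In Section~\ref{s.app} we deduce the following from Theorem~\ref{t.B}.

\begin{maincorollary}[A steady exponential mixer]\label{c.D}
On the flat torus $\TT^3$ there are a real-analytic divergence-free vector field $v$ and constants $C,c>0$ with the following property. For every $\vartheta_0\in H^1(\TT^3)$ of zero mean, the solution of $\partial_t\vartheta+v\cdot\nabla\vartheta=0$ with initial value $\vartheta_0$ satisfies
\[
\|\vartheta(t)\|_{H^{-1}}\le Ce^{-ct}\|\vartheta_0\|_{H^1}\quad\text{for all }t\ge0.
\]
\end{maincorollary}

\section{Preliminary results}

In this section we state the dynamical results that we quote, and we show that solid structures lift to finite coverings.

\subsection{From hyperbolic times to decay of correlations}
Let $g$ be a transitive $C^2$ diffeomorphism of a closed Riemannian manifold $N$. Assume that there is a continuous invariant splitting $TN=E^s\oplus E^{cu}$ with
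\begin{equation}\label{e.dom}
\|Dg|E^s_x\|<1\quad\text{and}\quad\|Dg|E^s_x\|\,\|Dg^{-1}|E^{cu}_{gx}\|<1\quad\text{for all }x\in N.
\end{equation}
Given $b>0$, define the \emph{expansion time}
\[
\mathcal E(x)=\inf\Big\{k\ge1:\ \frac1n\sum_{j=1}^n\log\|Dg^{-1}|E^{cu}_{g^jx}\|<-b\ \text{ for all }n\ge k\Big\}.
\]
The set $\{\mathcal E>n\}$ is called the \emph{tail of hyperbolic times}.

\begin{theorem}[Alves and Li]\label{t.AL}
Suppose that $\leb_D\{\mathcal E>n\}=O(e^{-cn})$ for some $c>0$ and some local unstable disk $D$ tangent to $E^{cu}$. Then $g$ has a solid GMY structure with exponential tail. Its disks are tangent to $E^{cu}$ and $E^s$, and can be taken inside any given neighborhood of $D$.
\end{theorem}

This is \cite[Theorem~A]{AL}, together with some features of the structure constructed there. We locate them using the numbering of the arXiv version. The structure lies in a cylinder of small height $\delta_s$ over a subdisk of $D$ of small radius $\delta_0$, and these constants can be taken arbitrarily small (Section~3.1). It is a union of whole unstable disks, and each $\Lambda_i$ is its part over a subdisk of $D$ (Section~5.1). All recurrence times are at least an arbitrarily large $n_0$, while the constants in (P$_3$) do not depend on $n_0$ (Sections~3.2 and~5.2). Hence (P$_3$) passes to compositions of branches.

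\begin{theorem}[\cite{Y}; \cite{CG} for the last item]\label{t.Y}
Suppose that $f$ has a GMY structure with exponential tail and $\gcd\{R_i\}=1$. Then $f$ has an invariant probability measure $\nu$, the SRB measure of the structure, with the following properties.
\begin{enumerate}
\item For $\leb_{\gamma^u}$-almost every point of each $\Lambda\cap\gamma^u$, the forward time averages of bounded uniformly continuous functions converge to their $\nu$-integrals.
\item There are $C,d>0$ such that $\mathcal C_\nu(\varphi,\psi\circ f^n)\le Ce^{-dn}\|\varphi\|_{\rm Lip}\|\psi\|_{\rm Lip}$ for bounded Lipschitz $\varphi,\psi$.
\item For bounded Lipschitz $\varphi$ and $\varepsilon>0$, the set where $|\frac1n\sum_{j<n}\varphi\circ f^j-\int\varphi\,d\nu|>\varepsilon$ has exponentially small $\nu$-measure.
\end{enumerate}
\end{theorem}

Here the Lipschitz norm includes the supremum norm, and the form of the constant in (2) follows from the uniform boundedness principle. The proofs take place on the tower over $\Lambda$ and do not need the manifold to be compact.

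For flows we use the affine case of \cite[Theorem~2.7]{AGY}. Let $I,J$ be bounded open intervals and $\{I_k\}$ a partition mod $0$ of $I$ into open intervals. Let $F$ map each $I_k$ affinely onto $I$, with slope $\lambda_k$, where $\inf_k\lambda_k>1$. On $I_k\times J$ set
\begin{equation}\label{e.baker}
G(u,s)=(F(u),\lambda_k^{-1}s+d_k),
\end{equation}
and assume that the images $I\times J_k=G(I_k\times J)$ partition $I\times J$ mod $0$.

\begin{theorem}[Avila, Gou\"ezel and Yoccoz]\label{t.AGY}
Let $\bar r\colon\bigcup I_k\to[1,\infty)$ be a $C^1$ function such that:
\begin{enumerate}
\item $\bar r'/F'$ is bounded;
\item $\int e^{\varepsilon\bar r}du<\infty$ for some $\varepsilon>0$;
\item there is no $C^1$ function $\Psi$ on $I$ with $\bar r-\Psi\circ F+\Psi$ constant on each $I_k$.
\end{enumerate}
Consider the suspension flow of $G$ on $\{(u,s,\tau):0\le\tau<\bar r(u)\}$, with normalized Lebesgue measure. There are $C,d>0$ such that the correlation at time $t$ of any two bounded functions $U,V$ with bounded continuous derivatives on this region is at most $Ce^{-dt}\|U\|_{C^1}\|V\|_{C^1}$.
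\end{theorem}

\subsection{Finite coverings}

\begin{lemma}\label{l.lift}
Let $p\colon\widehat W\to W$ be a finite Riemannian covering, $g$ a diffeomorphism of $W$, and $\hat g$ a diffeomorphism of $\widehat W$ lifting $g$. Suppose that $g$ has a solid GMY structure $\Lambda$ with exponential tail, whose disks lie in an evenly covered open set $B$. Then the lift $\widehat\Lambda$ of $\Lambda$ to any sheet over $B$ is a solid GMY structure for $\hat g$ with exponential tail. Its induced map is the first return to $\widehat\Lambda$ of the lift of $g^R$.
\end{lemma}

\begin{proof}
Write $p^{-1}(B)=B\times\{1,\dots,e\}$ and $\widehat\Lambda=\Lambda\times\{1\}$. For $x\in B\cap g^{-R_i}(B)$ we have $\hat g^{R_i}(x,j)=(g^{R_i}x,\pi_{i,x}(j))$, where $\pi_{i,x}$ is a permutation which is locally constant in $x$. Any two points of $\Lambda_i$ are joined by a path in a disk $\gamma^u\cap\Lambda_i$ followed by a path in a stable disk. By solidity and (P$_1$), both paths lie in $B\cap g^{-R_i}(B)$. Hence $\pi_{i,x}$ equals a fixed permutation $\pi_i$ on $\Lambda_i$.

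Let $F=g^R$, and let $i_1,i_2,\dots$ be the itinerary of $x\in\Lambda$, so that $F^{j-1}x\in\Lambda_{i_j}$. Let $\ell(x)$ be the first $k\ge1$ with $\pi_{i_k}\cdots\pi_{i_1}(1)=1$, and put
\[
\widehat R=\sum_{j<\ell}R\circ F^j .
\]
The sets on which the word $i_1\dots i_\ell$ is constant lift to $s$-subsets of $\widehat\Lambda$. On each of them, $\hat g^{\widehat R}$ is the lift of a composition of branches. Properties (P$_0$)--(P$_4$) and solidity involve only the Markov property, intrinsic distances and Jacobians, so they are inherited once we know that $\ell$ is finite almost everywhere.

Permutations have finite order. Hence from each sheet that can be reached from sheet $1$, some word of length at most $e$ leads back to sheet $1$. Fix one such word for each of these sheets. By (P$_3$) and (P$_4$), on each $\gamma\in\Gamma^u$ the conditional probability that this word comes next, given the first $k$ symbols, is bounded below by a constant. Therefore $\leb_\gamma\{\ell>k\}=O(e^{-c_1k})$ for some $c_1>0$.

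The same distortion bounds and the exponential tail of $R$ give $\varepsilon,C_1>0$ such that $\int_\gamma\exp(\varepsilon\sum_{j<k}R\circ F^j)\,d\leb_\gamma\le C_1^k$ for all $k\geq 1$. So
\[
\leb_\gamma\{\widehat R>n\}\le O(e^{-c_1k})+e^{-\varepsilon n}C_1^k .
\]
Take $k=\lfloor\delta n\rfloor$ with $\delta>0$ small.
\end{proof}

\section{Surgery on a closed orbit}

We now construct, on a copy of $M$, a volume preserving flow which outside a link is a finite cover of an Anosov flow with one orbit removed.

\subsection{The reference flow}\label{s.model}
Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with eigenvalues $\lambda=e^\chi>1$ and $\lambda^{-1}$. Let $(u,s)$ be orthonormal coordinates along the corresponding eigendirections. Put
\[
N=(\TT^2\times\RR)/(z,t+1)\sim(Az,t).
\]
The tori $\{t=\text{const}\}$ are called \emph{fibers}. The vector fields and the form
\[
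e_u=\lambda^{-t}\partial_u,\qquad e_c=\partial_t,\qquad e_s=\lambda^t\partial_s,\qquad\omega_0=dt\wedge du\wedge ds
\]
are well defined on $N$. The \emph{reference metric} is the one making this frame orthonormal. The flow $Y^t$ of $e_c$ preserves $\omega_0$, and in this frame $DY^t=\operatorname{diag}(\lambda^t,1,\lambda^{-t})$.

Let $\Theta$ be the closed orbit through the origin and $N_*=N\setminus\Theta$. Near $\Theta$ set
\[
x=\lambda^tu,\qquad y=\lambda^{-t}s,\qquad x+iy=\rho e^{i\phi}.
\]
Then $(x,y,t)$, with $t\in\RR/\ZZ$, are coordinates on a solid torus $\{\rho<\rho_0\}$ around $\Theta$. In them $\omega_0=\rho\,dt\wedge d\rho\wedge d\phi$, and the flow is given by $\dot x=\chi x$, $\dot y=-\chi y$, $\dot t=1$. In polar form,
\begin{equation}\label{e.polar}
\dot\rho=\chi\rho\cos2\phi,\qquad\dot\phi=-\chi\sin2\phi,\qquad\dot t=1 .
\end{equation}

\subsection{The figure-eight knot}
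We use three topological facts.
\begin{itemize}
\item[(T$_1$)] The complement of the figure-eight knot in $S^3$ fibers over the circle, with fiber the punctured torus and monodromy $A$. So it is diffeomorphic to $N_*$; see \cite{BW}.
\item[(T$_2$)] The meridian of a nontrivial knot is the only slope whose filling is $S^3$ \cite{GL}.
\item[(T$_3$)] Every closed connected orientable three-manifold is a finite branched covering of $S^3$, with branch set the figure-eight knot \cite{HLM}.
\end{itemize}

\begin{lemma}\label{l.meridian}
The meridian of the knot is represented by the circles $\{\rho,\phi=\text{const}\}$.
\end{lemma}

\begin{proof}
Let $\mathsf t$ and $\mathsf p$ be the classes of the $t$-circle and the $\phi$-circle on a torus $\{\rho=\text{const}\}$. Since $\mathsf p$ bounds a punctured fiber, it is the longitude. So the meridian is $\mathsf t+k\mathsf p$ for some integer $k$, up to sign.

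The matrix $A_0=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ satisfies $A_0^2=A$. Hence $(z,t)\mapsto(A_0z,t)$ is a diffeomorphism of $N_*$. Near $\Theta$ it reads $(x,y,t)\mapsto(\lambda^{1/2}x,-\lambda^{-1/2}y,t)$, so it fixes $\mathsf t$ and reverses $\mathsf p$. Thus filling along $\mathsf t-k\mathsf p$ also gives $S^3$, and $k=0$ by (T$_2$).
\end{proof}

\subsection{Extension of the flow and of the volume}
The following lemma will allow us to prescribe the volume.

\begin{lemma}\label{l.moser}
On a closed orientable analytic manifold, every exact analytic form has an analytic primitive. Two diffeomorphic closed connected orientable manifolds with smooth positive probability volumes are related by a smooth diffeomorphism matching the volumes. It can be taken analytic if the manifolds and volumes are analytic.
\end{lemma}

\begin{proof}
By the embedding theorem of Morrey and Grauert \cite{Gr}, closed analytic manifolds have analytic Riemannian metrics, and smooth diffeomorphisms between them can be approximated by analytic ones. If $\Omega$ is exact and analytic, Hodge theory gives $\eta$ with $\Delta\eta=\Omega$ and $\Omega=d(d^*\eta)$. The form $\eta$ is analytic by elliptic regularity. The remaining claims follow from Moser's argument \cite{Mo}, whose time-dependent vector field is analytic when the volume forms and the primitive of their difference are analytic.
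\end{proof}

\begin{proposition}\label{p.surgery}
There is an analytic manifold diffeomorphic to $M$, still denoted by $M$, with an analytic volume form $\omega$, an analytic vector field $X$ preserving $\omega$, and an $X$-invariant link $L$, such that:
\begin{enumerate}
\item $\widehat N=M\setminus L$ is a connected finite covering $p\colon\widehat N\to N_*$, and $X$ and $\omega$ restrict to the lifts of $e_c$ and $\omega_0$;
\item $\iota_X\omega=d\xi$ for an analytic one-form $\xi$ on $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
By (T$_1$) and (T$_3$), there is a connected finite covering $p\colon\widehat N\to N_*$ such that $M$ is obtained by filling the ends of $\widehat N$. Each end is filled along the simple closed curve which covers a multiple of the meridian.

A component of $p^{-1}\{0<\rho<\rho_0\}$ has the form $(0,\rho_0)\times\RR^2/\mathcal L$. Here $(\phi,t)$ are the coordinates of $\RR^2$, and $\mathcal L$ is a subgroup of finite index in $2\pi\ZZ\times\ZZ$. Choose a basis $(0,j)$, $(2\pi k,l)$ of $\mathcal L$, with $j,k\ge1$. By Lemma~\ref{l.meridian}, the filling slope is $(0,j)$. Put
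\[
w=\rho\,e^{2\pi it/j}.
\]
The coordinates $(\phi,w)$ identify the component with the part $w\ne0$ of the solid torus
\[
\big(\RR\times\{|w|<\rho_0\}\big)\big/(\phi,w)\sim(\phi+2\pi k,\,e^{2\pi il/j}w),
\]
in which the class $(0,j)$ bounds a disk. Adding the circle $\{w=0\}$ at each end, we get a closed analytic manifold homeomorphic to $M$. Since the dimension is three, it is diffeomorphic to $M$. Let $L$ be the union of the added circles.

In the new coordinates, \eqref{e.polar} and $\omega_0$ become
\begin{equation}\label{e.new}
\dot\phi=-\chi\sin2\phi,\qquad\dot w=\Big(\chi\cos2\phi+\frac{2\pi i}{j}\Big)w,\qquad
\omega=-\frac{j}{2\pi}\,d\operatorname{Re}w\wedge d\operatorname{Im}w\wedge d\phi .
\end{equation}
These expressions are analytic at $w=0$, the form does not vanish there, and $\{w=0\}$ is invariant. This proves (1).

For (2), the closed form $\iota_{e_c}\omega_0=du\wedge ds$ equals $dx\wedge dy+\chi\,d(xy)\wedge dt$ near $\Theta$. It therefore has the local primitive
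\[
\xi_0=\tfrac12\rho^2(d\phi+\chi\sin2\phi\,dt).
\]
Since $N_*$ is a knot complement, $H^2(N_*;\RR)=0$, so it also has a primitive $\xi_1$ on $N_*$. On $\{0<\rho<\rho_0\}$ we can write $\xi_1-\xi_0=c_1d\phi+c_2dt+d\kappa$, with constants $c_1,c_2$ and a smooth function $\kappa$. Subtract from $\xi_1$ the globally defined closed form $c_2dt$ and the differential of a cutoff of $\kappa$. We get a primitive on $N_*$ which equals $\xi_0+c_1d\phi$ near $\Theta$. Its lift extends smoothly to $M$, because
\[
\rho^2=|w|^2\quad\text{and}\quad\rho^2dt=\frac j{2\pi}\operatorname{Im}(\bar w\,dw).
\]
Thus $\iota_X\omega$ is exact on $M$, and Lemma~\ref{l.moser} gives an analytic primitive.
\end{proof}

By \eqref{e.new}, each component of $L$ consists of hyperbolic equilibria and heteroclinic orbits. In particular, the extension creates no neutral behavior.

\section{Tail of hyperbolic times}

The map $Y^q$ has a zero exponent along $e_c$. In this section we perturb it away from $\Theta$ and check the hypotheses of Theorem~\ref{t.AL}.

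\subsection{The perturbation}
Put $t_1=0$ and $t_2=1/2$. Choose nonzero $z_1,z_2\in\TT^2$ with $z_1\notin\{z_2,Az_2\}$. For small $\epsilon>0$, the boxes
\[
B_j=\{(z_j+(u,s),t):\ |u|,|s|\le2\epsilon,\ |t-t_j|\le0.4\},\qquad j=1,2,
\]
are embedded, disjoint and contained in $N_*$. We use $(u,s,t)$ as coordinates in them.

Take smooth functions $\eta$ and $\zeta$ with compact supports in $(-\epsilon,\epsilon)$ and $(-0.4,0.4)$, such that $\eta(0)=1$ and $\zeta(\tau)=1+\tau$ for $|\tau|\le0.3$. Let $H=\eta(u)\eta(s)\zeta(t-t_j)$ in $B_j$. Define $h$ as the time-$\delta$ map of the divergence-free vector field $H_t\partial_u-H_u\partial_t$, extended by zero outside the boxes.

In the boxes, write $h(u,s,t)=(U,s,T)$ and put $a=\partial U/\partial u$. Outside them, put $a=1$ and $T=t$. Then
\[
a=1+\delta H_{tu}+O(\delta^2),\qquad T=t-\delta H_u+O(\delta^2).
\]
Pick $u_*$ with $\eta'(u_*)\ne0$, and fix $\delta>0$ so small that $a\ge1/2$ everywhere and
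\begin{equation}\label{e.nondeg}
a\ne1\quad\text{and}\quad T\ne t\quad\text{at all points }(u_*,0,t)\in B_j\text{ with }|t-t_j|\le0.3 .
\end{equation}
Every fiber contains such a point. The mean of $a$ on each $u$-segment crossing a box is $1$, since $h$ fixes the endpoints. So $a$ has mean $1$ on every fiber, and is not constant on it. By Jensen's inequality and compactness, there is $b>0$ such that the mean of $\log a$ on every fiber is at most $-5b$.

On each fiber, $e_u$ generates a minimal translation flow. Its time averages converge uniformly, and also uniformly in $t$, as one sees by approximating with trigonometric polynomials. Hence we can fix $\ell\ge1$ such that
\begin{equation}\label{e.mean}
\text{the mean of $\log a$ on each $e_u$-segment of length at least $\ell$ is at most $-4b$.}
\end{equation}

For a large integer $q$, put
\[
g=Y^q\circ h,\qquad Q=\lambda^q,\qquad E^{cu}=\RR e_u\oplus\RR e_c .
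\]
The map $g$ preserves $\omega_0$, $\Theta$ and $E^{cu}$. In the rest of this section, implied constants do not depend on $q$. The \emph{adapted metric} is the one making $(Q^{1/2}e_u,e_c,e_s)$ orthonormal.

\begin{lemma}\label{l.ph}
For large $q$, the map $g$ is partially hyperbolic, with $TN=E^s\oplus E^c\oplus E^u$ and $E^c\oplus E^u=E^{cu}$. As $q\to\infty$, we have $E^u\to\RR e_u$ and $E^s\to Dh^{-1}(\RR e_s)$ uniformly. In the adapted metric,
\begin{equation}\label{e.norms}
\|Dg|E^s_x\|=O(Q^{-1}),\qquad\|Dg^{-1}|E^{cu}_{gx}\|\le a(x)+O(Q^{-1/2}).
\end{equation}
\end{lemma}

\begin{proof}
The map $h$ preserves the planes $\{s=\text{const}\}$ and the area $du\,dt$ on them. So the matrix $(h_{ij})$ of $Dh|E^{cu}$ in the frame $(e_u,e_c)$ has $h_{11}=\lambda^{T-t}a$ and determinant $\lambda^{T-t}$. Moreover, $Dh$ multiplies the $e_s$-coordinate by $\lambda^{t-T}$. For small $|\kappa|$,
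\begin{equation}\label{e.slope}
Dg(e_u+\kappa e_c)=\mathcal J\,(e_u+\kappa_1e_c),\qquad\mathcal J=Q(h_{11}+h_{12}\kappa),\qquad\kappa_1=\frac{h_{21}+h_{22}\kappa}{\mathcal J}.
\end{equation}
Thus a fixed narrow cone about $e_u$ in $E^{cu}$ is mapped into a cone of width $O(Q^{-1})$, with expansion comparable to $Q$. The determinant of $Dg|E^{cu}$ is also comparable to $Q$, so the complementary rate in $E^{cu}$ is bounded above and below.

Similarly, $DY^{-q}$ maps a fixed wide cone about $e_s$ into a cone of width $O(Q^{-1})$, and $Dh^{-1}$ maps the latter back into the wide cone. The cone criterion now gives the splitting and the limit directions. On $E^s$ the adapted norm is comparable to the $e_s$-coordinate, which gives the first estimate in \eqref{e.norms}.

The lower right entry of $(h_{ij})^{-1}$ is $h_{11}/\det(h_{ij})=a$. Hence the matrices of $Dg^{-1}|E^{cu}_{gx}$ in the frames $(e_u,e_c)$ and $(Q^{1/2}e_u,e_c)$ are, respectively,
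\[
\begin{pmatrix}O(Q^{-1})&O(1)\\O(Q^{-1})&a(x)\end{pmatrix}
\quad\text{and}\quad
\begin{pmatrix}O(Q^{-1})&O(Q^{-1/2})\\O(Q^{-1/2})&a(x)\end{pmatrix}.
\]
This gives the second estimate.
\end{proof}

In particular, \eqref{e.dom} holds in the adapted metric for large $q$. We define $\mathcal E$ using this metric and the constant $b$ above.

\subsection{Estimates on the expansion time}

\begin{proposition}\label{p.tail}
For large $q$ there is $c>0$ such that $\leb_D\{\mathcal E>n\}=O(e^{-cn})$ for every compact disk $D$ tangent to $E^{cu}$.
\end{proposition}

\begin{proof}
Call a curve \emph{admissible} if its velocity is $e_u+\kappa e_c$, with $|\kappa|\le C_0/Q$ and $|\dot\kappa|\le1$. Call the length of its parameter interval its \emph{size}. By \eqref{e.slope}, for a suitable $C_0$ and all large $q$, the image of an admissible curve is admissible after reparametrization. Indeed, the derivative of $\kappa_1$ in the new parameter is $O(Q^{-2})$. The parameter is stretched by the factor $\mathcal J$, which is comparable to $Q$, and $\log\mathcal J$ has derivative $O(1)$ along the curve.

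Let $\Gamma$ be an $e_u$-segment of length $\ell$, with normalized length as probability measure. Choose successively finer partitions $\mathcal P_0=\{\Gamma\},\mathcal P_1,\dots$ into intervals, such that $g^k(P)$ has size in $[\ell,2\ell]$ for each $P\in\mathcal P_k$. Put $\varphi_k=\log a\circ g^k$.

For $P\in\mathcal P_k$, the sizes of the curves $g^j(P)$ with $j<k$ add up to $O(\ell/Q)$. So the stretching factor of $g^k$ on $P$ is constant up to a factor $1+O(\ell/Q)$. As $q\to\infty$, the curve $g^k(P)$ is uniformly close to the $e_u$-segment with the same initial point and size. Hence \eqref{e.mean} gives, for large $q$,
\[
\mathbb E(\varphi_k\mid\mathcal P_k)\le-3b\quad\text{for all }k\ge0 .
\]
The oscillation of $\varphi_k$ on each element of $\mathcal P_{k+1}$ is $O(\ell/Q)$, which we may assume is at most $b/2$.

The functions $\Delta_k=\mathbb E(\varphi_k\mid\mathcal P_{k+1})-\mathbb E(\varphi_k\mid\mathcal P_k)$ are uniformly bounded martingale differences. By \eqref{e.norms}, for large $q$ and all $x\in\Gamma$,
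\[
\log\|Dg^{-1}|E^{cu}_{g^{k+1}x}\|\le\varphi_k(x)+b/2\le\Delta_k(x)-2b .
\]
So the inequality defining $\mathcal E$ can fail at time $n$ only if $\sum_{k<n}\Delta_k\ge bn$. By the Azuma--Hoeffding inequality, this has probability at most $e^{-cn}$, with $c>0$ independent of $\Gamma$. Summing over later times, we get $\leb_\Gamma\{\mathcal E>n\}=O(e^{-cn})$ uniformly in $\Gamma$.

Finally, $D$ is covered by finitely many smooth one-parameter families of such segments, and we apply Fubini's theorem.
\end{proof}

\subsection{Accessibility}
The strong stable and unstable foliations of $g$, restricted to $N_*$, lift to foliations of $\widehat N$. An \emph{$su$-path} is a finite concatenation of arcs in their leaves.

\begin{proposition}\label{p.acc}
For large $q$, any two points of $\widehat N$ are joined by an $su$-path in $\widehat N$.
\end{proposition}

\begin{proof}
An accessibility class with nonempty interior is open, since $su$-paths can be moved continuously with their initial point. As $\widehat N$ is connected, it is enough to show that every class has nonempty interior. Let
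\[
V=\bigcup_{j=1,2}\{(u,s,t)\in B_j:\ \tfrac54\epsilon<u,s<\tfrac74\epsilon,\ |t-t_j|<0.3\}.
\]
This open set meets every fiber, so it meets every forward and every backward orbit of $e_u$. By compactness and Lemma~\ref{l.ph}, for large $q$ it meets every half-leaf of the unstable foliation of $g$.

An unstable leaf meets $\Theta$ at most once. Otherwise, backward iteration would give arbitrarily short unstable arcs with both endpoints on $\Theta$, whereas the coordinate $x$ of Section~\ref{s.model} is strictly monotone along such arcs. So every point of $N_*$ is joined to $V$ by an unstable arc in $N_*$. The boxes are evenly covered. It therefore remains to show that, from any $P_0=(u_0,s_0,t_0)\in V$, the $su$-paths inside the box reach an open set.

Consider the following path with three legs. Follow the stable leaf of $P_0$ to the plane $\{s=0\}$. Then follow the unstable leaf until $u=u_*$. Then follow the stable leaf back to the plane $\{s=s_0\}$.

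We first compute this path for the limit line fields $Dh^{-1}(\RR e_s)$ and $\RR e_u$. Since $u_0>\epsilon$, the first leg lies outside the support of $H$ and ends at $(u_0,0,t_0)$. The second ends at $(u_*,0,t_0)$. Write $h(u_*,0,t_0)=(U,0,T)$. The third leg lies in $h^{-1}\{(U,s,T):|s|\le2\epsilon\}$, and ends at $(U,s_0,T)$ because $s_0>\epsilon$. By \eqref{e.nondeg}, $|T-t_0|$ is bounded below independently of $P_0$.

The limit line fields are smooth, so the actual legs converge uniformly to these as $q\to\infty$. Also, the unstable plaque of $P_0$ in the box converges to the line $\{s=s_0,\,t=t_0\}$. Hence, for large $q$, the endpoint of the path is not on this plaque.

Now let the length of the second leg vary from zero to its full value. The endpoints describe a continuous curve in the plane $\{s=s_0\}$, joining two different unstable plaques of that plane. The plaques which it meets cover an open subset of the plane. The stable plaques through this subset cover an open subset of the box.
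\end{proof}

We fix $q$ for which the results of this section hold.

\section{Gibbs-Markov-Young structure}\label{s.gmy}

In this section we prove Theorem~\ref{t.A} and Corollary~\ref{c.C}. By Lemma~\ref{l.moser}, we may work on the manifold of Proposition~\ref{p.surgery} and take $m$ to be the normalized volume of $\omega$.

\subsection{The structure on the covering}
By Proposition~\ref{p.acc}, $g$ is accessible on $N$, since points of $\Theta$ are joined to $N_*$ by stable arcs. A volume preserving accessible $C^2$ partially hyperbolic diffeomorphism with one-dimensional center is ergodic \cite{BuW}. In particular, $g$ is transitive.

By Proposition~\ref{p.tail} and Fubini's theorem, $\mathcal E$ is finite almost everywhere. So both Lyapunov exponents along $E^{cu}$ are at least $b$, and the third is negative. Pesin's unstable manifold theorem provides a local unstable disk $D$ tangent to $E^{cu}$, which we may take inside an open ball $B\subset N_*$. By Proposition~\ref{p.tail} and Theorem~\ref{t.AL}, $g$ has a solid GMY structure with exponential tail whose disks lie in $B$.

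The vector field defining $h$ vanishes near $\Theta$. Its lift therefore extends by zero to a smooth divergence-free field on $M$. Let $\hat h$ be its time-$\delta$ map, and put
\[
\hat g=X^q\circ\hat h .
\]
This is a $C^\infty$ diffeomorphism of $M$ which preserves $m$ and $L$, and lifts $g|N_*$. We give $\widehat N$ the lift of the adapted metric.

By Lemma~\ref{l.lift}, $\hat g|\widehat N$ has a solid GMY structure $\widehat\Lambda$ with exponential tail. Let $k$ be the greatest common divisor of its recurrence times, and define
\[
f=\hat g^{\,k}.
\]
Dividing the recurrence times by $k$, we obtain a GMY structure for $f$ with exponential tail and greatest common divisor $1$. Let $\nu$ be the measure on $\widehat N$ given by Theorem~\ref{t.Y}.

Item (1) of Theorem~\ref{t.A} follows by running the two vector fields in turn, with smooth cutoffs in time. For item (2), the lifted metric is comparable to a smooth metric of $M$ on compact subsets of $\widehat N$, and almost every orbit returns infinitely often to such a subset. Hence the exponents of $f$ are $k$ times those of $g$.

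\subsection{The invariant measure}
The next lemma completes the proof of item (3).

\begin{lemma}
We have $\nu=m$.
\end{lemma}

\begin{proof}
Let $E^+$ be the set of points of $\widehat N$ at which the forward time averages of all $\varphi\in C_c(\widehat N)$ converge to $\int\varphi\,d\nu$. Define $E^-$ in the same way with backward averages. By Birkhoff's theorem, $E^+=E^-$ mod $0$. The functions in $C_c(\widehat N)$ are uniformly continuous for the lifted metric. So $E^+$ is a union of stable leaves and $E^-$ is a union of unstable leaves. Both foliations are absolutely continuous, being local copies of the strong foliations of $g$.

Let $O$ be the open set of points having a neighborhood contained in $E^+$ mod $0$. The structure is solid, so by Theorem~\ref{t.Y}(1) almost every point of a disk of $\Gamma^u$ belongs to $E^+$. The stable plaques through this disk cover an open set. By absolute continuity, $O$ is nonempty.

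Let $x\in O$, and let $x'$ be on the stable or unstable leaf of $x$. Take a thin foliation box along the arc from $x$ to $x'$. By absolute continuity, almost every plaque of the box meets $E^+$ in the stable case, or $E^-$ in the unstable case, and so is contained in that set. Hence $x'\in O$.

Proposition~\ref{p.acc} now gives $O=\widehat N$, so that $m(E^+)=1$. Integrating the time averages with respect to $m$, we find $\int\varphi\,dm=\int\varphi\,d\nu$ for all $\varphi\in C_c(\widehat N)$.
\end{proof}

\subsection{Smooth observables}
Near $L$, the lifted metric and a smooth metric of $M$ are comparable, respectively, to
\[
d\rho^2+\rho^2d\phi^2+dt^2\quad\text{and}\quad d\rho^2+d\phi^2+\rho^2dt^2 .
\]
So a function $\varphi\in C^1(M)$ has gradient $O(\rho^{-1}\|\varphi\|_{C^1})$ in the lifted metric. Let $\kappa_\varepsilon$ be a cutoff equal to $0$ on $\{\rho\le\varepsilon\}$ and to $1$ outside $\{\rho\le2\varepsilon\}$, with gradient $O(\varepsilon^{-1})$. Then $\kappa_\varepsilon\varphi$ has Lipschitz norm $O(\varepsilon^{-1}\|\varphi\|_{C^1})$ on $\widehat N$, and it differs from $\varphi$ on a set of measure $O(\varepsilon^2)$. By Theorem~\ref{t.Y}(2),
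\[
\mathcal C_m(\varphi,\psi\circ f^n)\le C(\varepsilon^{-2}e^{-dn}+\varepsilon^2)\|\varphi\|_{C^1}\|\psi\|_{C^1}.
\]
The choice $\varepsilon=e^{-dn/4}$ gives item (4), and Theorem~\ref{t.A} is proved.

For Corollary~\ref{c.C}, let $\varphi$ be continuous on $M$. Choose smooth functions $\varphi^-\le\varphi\le\varphi^+$ which are constant near $L$ and satisfy $\int(\varphi^+-\varphi^-)\,dm<\varepsilon/2$. They are bounded and Lipschitz on $\widehat N$. Now apply Theorem~\ref{t.Y}(3) to $\varphi^\pm$, with $\varepsilon/2$ in place of $\varepsilon$.

\section{Time change of the flow}\label{s.flow}

In this section we prove Theorem~\ref{t.B}. The flow of $X$ is not mixing, since $e^{2\pi it}$ is an eigenfunction. We change its speed using the form $\xi$ of Proposition~\ref{p.surgery}.

\subsection{The induced map}
Let $S\subset\widehat N$ be the preimage of the punctured fiber $\{t=0\}$. It is a finite covering of $\TT^2\setminus\{0\}$, possibly disconnected, and the return map $X^1|S$ is a lift of $A$.

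The flow of $X$ is ergodic. Indeed, by the Hopf argument an invariant function is almost everywhere constant along the orbits of the lifts of $e_u$ and $e_s$, as well as along those of $X$. These fields form a smooth frame on the connected manifold $\widehat N$. Consequently $X^1|S$ is ergodic for the area.

Take a Markov partition for $A$ into small rectangles with sides along the eigendirections \cite{AW}. Choose a rectangle whose closure avoids the origin. The area corresponds to an irreducible finite Markov chain. So, apart from boundaries, the first return map to this rectangle is a solid GMY structure with affine branches and exponential tail.

By Lemma~\ref{l.lift}, the same holds for the first return map $G$ of $X^1$ to a lift $\Pi=I\times J\subset S$ of the rectangle. Thus $G$ has the form \eqref{e.baker}, with $\lambda_k=\lambda^{n_k}$, where the return times $n_k$ have exponential tail. There are infinitely many branches. Otherwise, by ergodicity, finitely many iterates of the compact set $\overline\Pi$ would cover the noncompact surface $S$.

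\subsection{The roof function}
On $\overline\Pi$ we have $d\xi=du\wedge ds$. Hence
\[
\xi|_{\overline\Pi}=-s\,du+d\sigma
\]
for a smooth function $\sigma$. Fix a constant $K\ge1+\max|\xi(X)|+2\max|\sigma|$, and define
\[
Z=\frac{X}{K+\xi(X)} .
\]
This is an analytic vector field on $M$ which preserves the analytic volume form $(K+\xi(X))\,\omega$. On $\widehat N$ it is the Reeb field of $K\,dt+\xi$. By Lemma~\ref{l.moser}, it suffices to prove that $Z$ is exponentially mixing for this volume.

The time that $Z$ takes to go from $z\in I_k\times J$ to $G(z)$ is
\[
r(z)=\int_0^{n_k}(K+\xi(X))(X^\tau z)\,d\tau .
\]
Since $\iota_Xd\xi=0$, the Lie derivative of $\xi$ along $X$ is $d(\xi(X))$. Therefore, on $I_k\times J$,
\[
dr=G^*\xi-\xi=-\lambda_kd_k\,du+d(\sigma\circ G-\sigma).
\]
It follows that $\bar r=r-\sigma\circ G+\sigma$ depends only on $u$, and
\begin{equation}\label{e.roof}
\bar r'=-\lambda_kd_k\quad\text{and}\quad1\le\bar r\le Cn_k\quad\text{on }I_k .
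\end{equation}

\begin{lemma}
The function $\bar r$ satisfies the hypotheses of Theorem~\ref{t.AGY}.
\end{lemma}

\begin{proof}
The numbers $d_k$ are bounded and the $n_k$ have exponential tail, so (1) and (2) follow from \eqref{e.roof}.

Suppose that $\bar r-\Psi\circ F+\Psi$ is constant on each $I_k$, for some $C^1$ function $\Psi$. Let $h_k\colon I\to I_k$ be the inverse branches of $F$. Let $s_k\in\overline{J_k}$ be the fixed point of $s\mapsto\lambda_k^{-1}s+d_k$. Differentiating and using \eqref{e.roof}, we get $\Psi'=-d_k+\lambda_k^{-1}\Psi'\circ h_k$, that is,
\[
\Psi'+s_k=\lambda_k^{-1}(\Psi'+s_k)\circ h_k .
\]
For all but at most two indices $k$, the closure of $I_k$ lies in $I$, so that $\Psi'$ is bounded on $I_k$. For these indices, iterating the identity gives $\Psi'\equiv-s_k$. Thus infinitely many of the intervals $\overline{J_k}$ have a common point. This is impossible, because their interiors are disjoint.
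\end{proof}

\subsection{Decay of correlations}
On the suspension space of $G$ with roof $\bar r$, define
\[
\Phi(z,\tau)=Z^{\tau-\sigma(z)}(z).
\]
The definition of $\bar r$ gives $\Phi(z,\bar r(z))=\Phi(Gz,0)$, so $\Phi$ intertwines the suspension flow with the flow of $Z$. The flux form of $Z$ through $\Pi$ is $\iota_X\omega=du\wedge ds$, and almost every orbit meets $\Pi$. Hence $\Phi$ sends normalized Lebesgue measure to the normalized invariant volume of $Z$, which we denote by $m$.

Since $Z$ is smooth and $M$ is compact, there is $c_1>0$ with $\|D\Phi(z,\tau)\|\le Ce^{c_1\tau}$. By the exponential tail, the set $\{\tau>\tau_0\}$ has measure $O(e^{-c_2\tau_0})$ for some $c_2>0$.

Given $\varphi,\psi\in C^1(M)$, multiply $\varphi\circ\Phi$ and $\psi\circ\Phi$ by a cutoff in $\tau$ which equals $1$ for $\tau\le\tau_0$ and $0$ for $\tau\ge\tau_0+1$. Theorem~\ref{t.AGY} then gives
\[
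\mathcal C_m(\varphi,\psi\circ Z^t)\le C\big(e^{2c_1\tau_0-dt}+e^{-c_2\tau_0}\big)\|\varphi\|_{C^1}\|\psi\|_{C^1}.
\]
Taking $\tau_0=dt/(2c_1+c_2)$ completes the proof of Theorem~\ref{t.B}.

\section{Application}\label{s.app}

We prove Corollary~\ref{c.D}. Let $v$ be the analytic vector field given by Theorem~\ref{t.B} for $\TT^3$ with Lebesgue measure, and let $v^t$ be its flow. Then $\vartheta(t)=\vartheta_0\circ v^{-t}$. For $\psi\in H^1(\TT^3)$,
\[
\int\vartheta(t)\,\psi\,dm=\int\vartheta_0\cdot(\psi\circ v^t)\,dm .
\]
For $\varphi\in H^1(\TT^3)$ and $\Xi\ge1$, let $\varphi_\Xi$ be the sum of the Fourier modes of $\varphi$ with frequency at most $\Xi$. It has the same mean as $\varphi$, and
\[
\|\varphi-\varphi_\Xi\|_{L^2}\le C\,\Xi^{-1}\|\varphi\|_{H^1},\qquad\|\varphi_\Xi\|_{C^1}\le C\,\Xi^{3/2}\|\varphi\|_{H^1}.
\]
Apply this to $\vartheta_0$ and $\psi$, and use exponential mixing for the truncations. Since $\vartheta_0$ has zero mean and $v^t$ preserves $m$,
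\[
\Big|\int\vartheta(t)\,\psi\,dm\Big|\le C\big(\Xi^3e^{-dt}+\Xi^{-1}\big)\|\vartheta_0\|_{H^1}\|\psi\|_{H^1}.
\]
Choosing $\Xi=e^{dt/4}$ and taking the supremum over $\|\psi\|_{H^1}\le1$, we obtain Corollary~\ref{c.D} with $c=d/4$.

\end{document}
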